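\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ot}{\otimes}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\hi}{{\mathrm{hi}}}
\newcommand{\lo}{{\mathrm{lo}}}

\title{Beating the ratio $(\log n/n)^{(d-2)/2}$ for real and\\
conjugate complex forms on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The best known polynomial-time approximation ratio for optimizing a form of
degree $d\ge3$ over the real or complex unit sphere is
$\Omega((\log n/n)^{(d-2)/2})$. For every fixed $c>0$ we give a randomized
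polynomial-time algorithm with ratio $\exp(c(\log n)^{1/7})\,n^{-(d-2)/2}$.
The improvement exceeds every power of $\log n$. It applies to real-valued
general conjugate forms, to real forms, and to the spectral norm of real and
complex tensors.
\end{abstract}

\section{Introduction}

A \emph{real-valued general conjugate form} of degree $d$ is a homogeneous
polynomial $g$ of degree $d$ in $(v,\bar v)$, $v\in\C^n$, that takes only real
values. Let $g_{\max}$ and $g_{\min}$ be its extreme values on the unit sphere.
For odd $d$, a unit vector $v$ \emph{achieves ratio} $\rho$ if
$g(v)\ge\rho g_{\max}$. For even $d$, where $g_{\max}$ can be negative, one uses
the relative ratio: $g(v)-g_{\min}\ge\rho(g_{\max}-g_{\min})$. The same
definitions apply to real forms. The multilinear version of the problem is to
approximate the spectral norm of a tensor,
\[
 \|T\|=\max\{\operatorname{Re}T(v_1,\dots,v_d):\ \|v_1\|=\dots=\|v_d\|=1\}.
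\]

\paragraph{Previous results.}
Fu, Jiang and Li \cite[Theorems 5.4 and 6.5]{FJL} obtain the ratio
\begin{equation}\label{eq:old}
 \Omega\big((\log n/n)^{(d-2)/2}\big)
\end{equation}
for complex tensors and for conjugate forms. (Their bounds contain a free
parameter, which must be constant for the number of samples to be polynomial.)
Over the reals, He, Li and Zhang \cite{HLZ} obtained $\Omega(n^{-(d-2)/2})$.
So \cite{So} improved this to \eqref{eq:old}, following the work of Khot and
Naor \cite{KN} on the cube. See \cite{HJLZ,HHJL} for other algorithms with the
same ratio.

Bhattiprolu, Ghosh, Guruswami, Lee and Tulsiani \cite{BGGLT} approximate the
maximum absolute value with ratio $\Omega((k/n)^{(d-2)/2})$ in time $n^{O(k)}$.
Jeronimo, Wu and Xu \cite{JWX} recently gave a shorter proof. For cubic forms,
Hsieh, Kothari, Pesenti and Trevisan \cite{HKPT} obtain a certified ratio
$\Omega(\sqrt{k/n})$ in time $2^{O(k)}n^{O(1)}$. Better ratios are known for
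special classes, such as $2\to q$ norms \cite{HT}. For general forms,
\eqref{eq:old} is to our knowledge still the best polynomial-time ratio, for
every $d\ge3$. To gain a factor $\gamma$ over $n^{-(d-2)/2}$, the known
trade-offs take time exponential in $\gamma^{2/(d-2)}$.

\paragraph{New results.}
We gain a factor $\gamma$ in time quasi-polynomial in $\gamma$.

\begin{theorem}\label{thm:tensor}
There is an absolute constant $c_0>0$ with the following property. Let $d\ge3$
and $2\le\gamma\le\exp(c_0(\log n)^{1/3})$. Given $T\in(\R^n)^{\ot d}$, a
randomized algorithm running in time $n^{d+O(1)}\exp(O(\log^7\gamma))$ finds,
with probability at least $1/2$, unit vectors with
\[
 T(v_1,\dots,v_d)\ge\frac{\gamma}{8}\,n^{-(d-2)/2}\,\|T\|.
\]
\end{theorem}

\begin{theorem}\label{thm:forms}
Fix $d\ge3$ and $c>0$. There is a randomized polynomial-time algorithm that,
given a real-valued general conjugate form of degree $d$ on $\C^n$ with
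$n\ge n_0(c,d)$, finds with probability at least $1/2$ a unit vector achieving
ratio
\[
 \frac{\exp\big(c(\log n)^{1/7}\big)}{n^{(d-2)/2}}.
\]
The same ratio is achieved for real forms on $\R^n$, and for the spectral norm
of tensors in $(\R^n)^{\ot d}$ or $(\C^n)^{\ot d}$.
\end{theorem}

Repetition makes the failure probability exponentially small. Both theorems
follow from the next one, whose guarantee does not depend on the dimension. For
a symmetric $3$-tensor $T$, write $T(v)$ for the matrix $T(v,\cdot,\cdot)$.

\begin{theorem}\label{thm:core}
Let $K\ge100$, and let $T$ be a symmetric $3$-tensor on $\R^n$ with $\|T\|\ge1$
and $\|T(v)\|_F^2\le K\|v\|^2$ for all $v$. Let $x$ maximize $T(x,x,x)$ on the
unit sphere. Given $T$ and $K$, a randomized algorithm running in time
$n^{O(1)}\exp(O(\log^7K))$ outputs a list of unit vectors that, with probability
at least $1/2$, contains a vector $u$ with $\ip ux\ge\exp(-O(\log^3K))$.
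\end{theorem}

We count real arithmetic operations, and we treat eigendecompositions and
Gaussian sampling as polynomial-time primitives. Convex programs are solved
only approximately. The constants in the exponents of the running times are
very large, and we have not optimized them. We do not improve the power of $n$
in \eqref{eq:old}, and we do not treat the roots-of-unity and unit-circle
models of \cite{FJL}.

\paragraph{Method.}
Suppose symmetric $r\times r$ matrices satisfy $\sum_iZ_i^2\preceq I$, and some
combination of them with a unit coefficient vector has norm $\Omega(1)$. Then a
Gaussian combination detects that vector with probability $r^{-O(1)}$. This
rounding idea is from Ma, Shi and Steurer \cite{MSS}. Applied directly to the
slices of $T$, it costs $n^{O(K)}$. We construct a different family of matrices
for which the constant is absolute.

Second-order optimality confines $x^{\ot3}$, up to a small error, to a
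computable space of low dimension (Section~\ref{sec:local}). Using this, a
semidefinite program produces a matrix $h$ that depends on $x$, has small
trace, and satisfies $x^\top hx\ge1/2$ (Section~\ref{sec:sdp}). The entries of a
power $h^p$ can be estimated with constant relative variance from $p^2$ tensor
copies of a vector derived from $x$. This sampling step is inspired by the
almost-periodicity method of Croot and Sisask \cite{CS}. The estimators are the
required matrices, and a tensor-train style truncation compresses them to
manageable size (Section~\ref{sec:round}).

\section{Notation and tools}

We write $[v]=vv^\top$ and $\ip XY=\tr X^\top Y$. For matrices, $\|\cdot\|$,
$\|\cdot\|_F$ and $\|\cdot\|_p$ are the operator, Frobenius and Schatten norms.
The partial trace over the $i$th tensor factor is $\tr_i$. The
\emph{compression} of $X$ to a subspace $W$ is the operator $\Pi_WX\Pi_W$ on
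$W$, where $\Pi_W$ is the orthogonal projector. We use three elementary facts:
\begin{itemize}
\item $[v+w]\preceq2[v]+2[w]$;
\item $[\sum_ic_iv_i]\preceq\sum_i[v_i]$ if $\sum_ic_i^2\le1$;
\item $\tr_2\sum_i(I\ot E_i)X(I\ot E_i)^\top\preceq c\tr_2X$ if $X\succeq0$ and
$\sum_iE_i^\top E_i\preceq cI$.
\end{itemize}
Banach's theorem \cite{Ban} states that $\|T\|=\max_{\|v\|=1}|T(v,\dots,v)|$ for
symmetric $T$. For symmetric $r\times r$ matrices with $\sum_iZ_i^2\preceq I$
and independent standard Gaussians $G_i$, we have \cite[Theorem 4.1.1]{Tro}
\begin{equation}\label{eq:tropp}
 \E\Big\|\sum_iG_iZ_i\Big\|\le\sqrt{2\log(2r)}.
\end{equation}

Let $X\succeq0$ be nonzero, with eigendecomposition $\sum_is_i[v_i]$. To
\emph{sample from} $X$ means to output the unit vector
$u=\sum_i\pm\sqrt{s_i/\tr X}\,v_i$, with independent uniform signs.

\begin{lemma}\label{lem:sample}
For every $x$, a sample $u$ from $X$ satisfies
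$\ip ux\ge\sqrt{x^\top Xx/(2\tr X)}$ with probability at least $1/24$.
\end{lemma}
\begin{proof}
The variable $a=\ip ux$ is symmetric, $\E a^2=x^\top Xx/\tr X$, and
$\E a^4\le3(\E a^2)^2$. The Paley--Zygmund inequality gives
$\Pr(a^2\ge\E a^2/2)\ge1/12$.
\end{proof}

The next inequality is known from work on the noncommutative Khintchine
inequality \cite{Buc}. We include a proof.

\begin{lemma}\label{lem:trace}
For symmetric matrices $B_\alpha$ and an integer $p\ge2$,
\[
 \sum_{\alpha_1,\dots,\alpha_p}\|B_{\alpha_1}\cdots B_{\alpha_p}\|_F^2
 \le\tr\Big(\sum_\alpha B_\alpha^2\Big)^p.
\]
\end{lemma}
\begin{proof}
Put $\mathcal E(X)=\sum_\alpha B_\alpha XB_\alpha$ and $\Delta=\mathcal E(I)$.
The left side is $\tr\mathcal E^p(I)$. It therefore suffices to show that
$\|\mathcal E(X)\|_{p/(i+1)}\le\|\Delta\|_p\|X\|_{p/i}$ for $X\succeq0$ and
$1\le i\le p-1$. For $i=p-1$ this is H\"older's inequality, because
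$\tr\mathcal E(X)=\tr\Delta X$.

For $i<p-1$, take the conjugate exponents $a=(p-1)/(p-1-i)$ and $b=(p-1)/i$.
Let $Y\succeq0$, and write $Y=\sum_jy_j[u_j]$ and $X=\sum_kx_k[v_k]$ in
orthonormal eigenbases. The weights $w_{jk}=\sum_\alpha(u_j^\top B_\alpha v_k)^2$
have row sums $u_j^\top\Delta u_j$ and column sums $v_k^\top\Delta v_k$. Two
applications of H\"older's inequality give
\[
 \ip Y{\mathcal E(X)}=\sum_{j,k}w_{jk}y_jx_k
 \le(\tr\Delta Y^a)^{1/a}(\tr\Delta X^b)^{1/b}
 \le\|\Delta\|_p\,\|Y\|_{p/(p-1-i)}\,\|X\|_{p/i}.
\]
Duality of the Schatten norms finishes the proof.
\end{proof}

\section{Reduction to Theorem \ref{thm:core}}

\begin{proof}[Proof of Theorem \ref{thm:tensor}]
Fix the first $d-3$ arguments of $T$ to be standard basis vectors, in all
possible ways. One of the resulting $3$-tensors has norm at least
$n^{-(d-3)/2}\|T\|$. So we may assume $d=3$ and $T\ne0$. Since
$\|T\|_F/n\le\|T\|\le\|T\|_F$, by trying $O(\log n)$ scalings we may also assume
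$4\le\|T\|\le8$.

Let $T_k(v)$ be the matrix obtained by putting $v$ in the $k$th argument. It
suffices to find $k$ and a unit vector $v$ with $\|T_k(v)\|\ge\gamma/\sqrt n$,
because a top singular pair then supplies the other two vectors. The algorithm
tries all the candidates below and keeps the best.

If $\|T\|_F^2\ge\gamma^2n$, then some $T_1(e_i)$ has Frobenius norm at least
$\gamma$, and $e_i$ works. Suppose $\|T\|_F^2<\gamma^2n$. The quadratic form
$v\mapsto\|T_k(v)\|_F^2$ has trace $\|T\|_F^2$. Hence the span $U_k$ of its
eigenvectors with eigenvalue above $\gamma^4$ has dimension at most
$n/\gamma^2$. Let $T'$ be $T$ with its $k$th argument projected onto
$U_k^\perp$, for $k=1,2,3$. Projecting one argument at a time gives
\[
 4\le\|T\|\le\|T'\|+\sum_{k=1}^3\ \max_{v\in U_k,\ \|v\|\le1}\|T_k(v)\|.
\]
If $\|T'\|<1$, one of the maxima is at least $1$. Every orthonormal basis of that
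$U_k$ then contains a vector $v$ with
$\|T_k(v)\|\ge(\dim U_k)^{-1/2}\ge\gamma/\sqrt n$.

Suppose finally that $\|T'\|\ge1$. For $v_i=(a_i,b_i,c_i)\in\R^{3n}$, define the
symmetric tensor
\[
 \widetilde T(v_1,v_2,v_3)=\sum_{\pi\in S_3}T'(a_{\pi(1)},b_{\pi(2)},c_{\pi(3)}).
\]
Then $\|\widetilde T\|\ge1$. For $v=(a,b,c)$, the matrix $\widetilde T(v)$ has
zero diagonal blocks, and its off-diagonal blocks are $T'_1(a),T'_2(b),T'_3(c)$
and their transposes. Thus $\|\widetilde T(v)\|_F^2\le2\gamma^4\|v\|^2$.

Apply Theorem~\ref{thm:core} with $K=\max(100,2\gamma^4)$. A maximizer $x$
satisfies $\widetilde T(\cdot,x,x)=\|\widetilde T\|x$. So with probability at
least $1/2$, some vector $u=(a,b,c)$ in the list satisfies
\[
 \|T'_1(a)\|+\|T'_2(b)\|+\|T'_3(c)\|\ge\|\widetilde T(u)\|
 \ge\widetilde T(u,x,x)\ge\ip ux\ge\exp(-O(\log^3\gamma)).
\]
For small enough $c_0$, this is at least $3\gamma/\sqrt n$. One of $a,b,c$,
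projected onto the corresponding $U_k^\perp$ and normalized, is then the
required vector.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:forms}]
Use Theorem~\ref{thm:tensor} with $\gamma=\exp((c+1)(\log n)^{1/7})$. This is
admissible for large $n$, and the running time is polynomial. The extra factor
$\exp((\log n)^{1/7})$ absorbs any loss that depends only on $d$. A real-valued
conjugate form is a real form on $\R^{2n}$, and the real part of a complex
multilinear form is a real multilinear form on $\R^{2n}$. So it remains to treat
a real form $f(v)=T(v,\dots,v)$ with $T$ symmetric.

For independent uniform signs $s_i$, the polarization identity reads
\[
 d!\,T(v_1,\dots,v_d)=\E\Big[s_1\cdots s_d\,f\Big(\sum_is_iv_i\Big)\Big].
\]
Try all signs and normalize $\sum_is_iv_i$, which has length at most $d$. This
gives a unit vector $v$ with $|f(v)|\ge\rho\max|f|$, where
$\rho=\Omega_d(\gamma n^{-(d-2)/2})$ and the maximum is over the sphere. For odd
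$d$, output the better of $\pm v$.

For even $d$, apply this to the form $f(v)-f(e_1)\|v\|^d$. Its maximum absolute
value is at least $(f_{\max}-f_{\min})/2$. The better of $v$ and $e_1$ then
exceeds $f_{\min}$ by at least $|f(v)-f(e_1)|\ge\rho(f_{\max}-f_{\min})/2$.
\end{proof}

The rest of the paper proves Theorem~\ref{thm:core}. We fix the notation
\[
 V=\R^n,\quad R=V\ot V,\quad\lambda=\|T\|\ge1,\quad z=x\ot x,\quad
 A_i=T(e_i),\quad\ell=\log K.
\]
Let $F:R\to V$ be the flattening $F(v\ot w)=T(\cdot,v,w)$. The hypothesis of
Theorem~\ref{thm:core} says that $FF^\top=\sum_iA_i^2\preceq KI$. By Banach's
theorem $T(x,x,x)=\lambda$, and first-order optimality gives $Fz=\lambda x$.

\section{Dominating the maximizer}\label{sec:local}

\begin{lemma}\label{lem:local}
For $0<\eta<1$ put $q=\lceil\log_4(24K^2/\eta)\rceil$ and
$\Lambda(\eta)=2K^{9q+1}$. In time polynomial in $n$ and $q$ one can compute
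$Q'_\eta\succeq0$ on $V^{\ot3}$ such that, with $Q_\eta=\tr_3Q'_\eta$,
\[
 [x^{\ot3}]\preceq Q'_\eta+\eta I,\qquad[z]\preceq Q_\eta+\eta I,\qquad
 \tr_1Q_\eta,\ \tr_2Q_\eta\preceq\Lambda(\eta)I.
\]
\end{lemma}
\begin{proof}
Let $B=T(x)/\lambda$. Then $Bx=x$, $\|B\|\le1$ and $\|B\|_F^2\le K$. For a unit
vector $v\perp x$, the second derivative of the cubic form along
$x\cos s+v\sin s$ at $s=0$ is $-3\lambda+6T(x,v,v)\le0$. So the eigenvalues of
$B$ on $x^\perp$ lie in $[-1,1/2]$.

Put $C=(B+B^2)/2$. For $b\in[-1,1/2]$ we have $|b+b^2|/2\le\min(|b|,1/2)$. Hence
$C$ has eigenvalue $c_1=1$ on $x$, and its other eigenvalues satisfy
$\sum_{i>1}c_i^{2q}\le4^{1-q}K$. Regard $T$ as a vector in $V^{\ot3}$, and set
$w=\lambda^{-1}(C^q)^{\ot3}T$ and $e=x^{\ot3}-w$. In an eigenbasis of $C$,
\[
 \|e\|^2=\lambda^{-2}\sum_{(i,j,k)\ne(1,1,1)}(c_ic_jc_k)^{2q}T_{ijk}^2
 \le3K\sum_{i>1}c_i^{2q}\le12K^24^{-q}\le\eta/2.
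\]

Let $\Phi(X)=\sum_iA_iXA_i$ and $\Psi=(\Phi+\Phi^2)^q$. Then
$\Psi(X)=\sum_\alpha E_\alpha XE_\alpha^\top$, where $E_\alpha$ runs over the
products of $q$ matrices from the list consisting of all $A_i$ and all $A_iA_j$.
The map $\Psi$ is self-adjoint, so
\[
 \sum_\alpha E_\alpha^\top E_\alpha=\Psi(I)\preceq(K+K^2)^qI\preceq K^{3q}I.
\]
In the expansion
\[
 C=\sum_i\frac{x_i}{2\lambda}A_i+\sum_{i,j}\frac{x_ix_j}{2\lambda^2}A_iA_j,
\]
the squares of the coefficients sum to at most $1$. The same is then true of the
expansion of $w$ in the vectors
$(E_{\alpha_1}\ot E_{\alpha_2}\ot E_{\alpha_3})T$. Therefore
$[w]\preceq\Psi^{\ot3}([T])$.

Define $Q'_\eta=2\Psi^{\ot3}([T])$. It can be computed by treating $\Psi$ as an
$n^2\times n^2$ matrix. We have $[x^{\ot3}]\preceq Q'_\eta+2[e]$. This inequality
and its partial trace give the first two claims. Tracing out any two factors of
$Q'_\eta$ gives at most $2K^{6q}\Psi(FF^\top)\preceq2K^{9q+1}I$.
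\end{proof}

We now fix the parameters
\begin{equation}\label{eq:par}
 \tau=K^{-7},\quad L=\frac{\Lambda(\tau)}{\tau},\quad
 p=\lceil\log_2(4L)\rceil,\quad
 \epsilon=\frac{2^{-p}}{16p\sqrt L},\quad\eta=\frac{\epsilon^4}{K^5}.
\end{equation}
The quantities $\log L$, $p$, $\log(1/\epsilon)$ and $\log(1/\eta)$ are all
$O(\ell^2)$, and $\log\Lambda(\eta)=O(\ell^3)$.

\section{The semidefinite program}\label{sec:sdp}

In this section and the next we are given a \emph{warm start}: a unit vector $u$
and a number $\beta\in[n^{-1/2},1]$ with $\ip ux\ge\beta$.

Write $Q_\tau=\sum_\alpha[w_\alpha]$, and define matrices $J_\alpha$ by
$J_\alpha v=(v^\top\ot I)w_\alpha$. The completely positive map
$\Gamma(X)=\sum_\alpha J_\alpha XJ_\alpha^\top$ satisfies
\[
 \Gamma([v])=(v^\top\ot I)Q_\tau(v\ot I),\qquad
 \Gamma(I)=\tr_1Q_\tau\preceq\tau LI.
\]
Put $Y=\tau^{-1}(\mathrm{id}\ot\Gamma)(Q_\eta)$. Then
\begin{equation}\label{eq:Y}
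 Y\succeq0,\qquad\tr_1Y=\tau^{-1}\Gamma(\tr_1Q_\eta)\preceq L\Lambda(\eta)I.
\end{equation}

The variables of the program are a symmetric matrix $M$ on $R$ and a matrix
$N=\sum_{a,b}N_{ab}\ot e_ae_b^\top$ on $R\ot V=V^{\ot3}$ whose blocks satisfy
$N_{ab}=N_{ba}=N_{ab}^\top$. Write $S=FMF^\top+\beta^2I$, a matrix on $V$. We
minimize $\|M\|_F^2$ subject to
\begin{align}
 &\tr M=1,\qquad\ip{T(u)}{FMF^\top}\ge\beta/2,\tag{C1}\label{C1}\\
 &0\preceq N\preceq M\ot I,\qquad\textstyle\sum_aN_{aa}\preceq LM,
   \tag{C2}\label{C2}\\
 &M\ot I-N\preceq2\tau\,S\ot(Q_\tau+\tau I)^{-1},\tag{C3}\label{C3}\\
 &N\preceq S\ot(Y+\eta LI).\tag{C4}\label{C4}
\end{align}
Note that \eqref{C2} implies $M\succeq0$.

\begin{lemma}\label{lem:sdp}
In time polynomial in $n$ and $\ell$ one can find a feasible pair $(M,N)$ for
which $m:=z^\top Mz$ satisfies
\begin{equation}\label{eq:m}
 m\ge\tfrac12\|M\|_F^2\ge\beta^2/K^4.
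\end{equation}
\end{lemma}
\begin{proof}
\emph{A feasible point.} Let $\Pi$ be the spectral projector of $\Gamma([x])$
for the eigenvalues above $\tau$. Then $\Pi\preceq\Gamma([x])/\tau$, so
$\tr\Pi\le x^\top(\tr_2Q_\tau)x/\tau\le L$. Take $M=[z]$ and $N=[z]\ot\Pi$. Then
$S\succeq[x]+\beta^2I$. Constraint \eqref{C2} is clear, and \eqref{C1} holds
because $\ip{T(u)}{\lambda^2[x]}=\lambda^3\ip ux\ge\beta$.

The projector $E=[x]\ot(I-\Pi)$ satisfies $\|E(Q_\tau+\tau I)E\|\le2\tau$ by the
choice of $\Pi$. Equivalently,
$(Q_\tau+\tau I)^{1/2}E(Q_\tau+\tau I)^{1/2}\preceq2\tau I$, that is,
$E\preceq2\tau(Q_\tau+\tau I)^{-1}$. Since $M\ot I-N=[x]\ot E$, this gives
\eqref{C3}. Constraint \eqref{C4} follows from
\[
 [x]\ot\Pi\preceq\tau^{-1}(\mathrm{id}\ot\Gamma)([z])
 \preceq\tau^{-1}(\mathrm{id}\ot\Gamma)(Q_\eta+\eta I)\preceq Y+\eta LI.
\]

\emph{Solving the program.} At this point, the inequalities in \eqref{C1},
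\eqref{C3} and \eqref{C4} have slack at least $n^{-O(1)}e^{-O(\ell^3)}$. For the
last two, the slack comes from the term $\beta^2I$ in $S$. The pair
$(I/n^2,\,I/(2n^3))$ has $\tr M=1$ and satisfies \eqref{C2} with slack
$n^{-O(1)}$. All the data have norm at most $n^{O(1)}e^{O(\ell^3)}$. So a
suitable convex combination of the two pairs is the center of a feasible ball of
radius $n^{-O(1)}e^{-O(\ell^3)}$, within the affine space defined by the
equality constraints. The feasible set has diameter $n^{O(1)}$. The ellipsoid
method \cite{GLS} therefore finds, in the stated time, a feasible pair whose
objective is within $\delta^2$ of the minimum, where $\delta=\beta^2/(16K^3)$.

\emph{The bound on $m$.} The feasible matrices $M$ form a compact convex set.
Its minimum-norm point $M_*$ satisfies $\ip{M_*}{M'}\ge\|M_*\|_F^2$ for every
feasible $M'$. Taking $M'=M$ gives $\|M-M_*\|_F\le\delta$. Taking $M'=[z]$ then
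gives
\[
 m\ge\|M_*\|_F^2-\delta\ge\|M\|_F^2-2\delta.
\]
Finally $\|F^\top T(u)F\|_F\le K^{3/2}$, so \eqref{C1} implies
$\|M\|_F^2\ge\beta^2/(4K^3)=4\delta$. This proves \eqref{eq:m}.
\end{proof}

Fix such a pair. Put $\mu=16\beta^2/\epsilon^2$, and split $M=M_\lo+M_\hi$ into
its spectral parts with eigenvalues $\le\mu$ and $>\mu$. Define
\[
 X_1=FMF^\top,\qquad X_2=\tr_2M_\hi.
\]
Call the pair \emph{regular} if $x^\top X_ix\le8\beta^2\tr X_i$ for $i=1,2$. If
the pair is not regular, sampling from $X_1$ or $X_2$ doubles the warm start
with constant probability, by Lemma~\ref{lem:sample}. If it is regular, we can
finish.

\begin{proposition}\label{prop:round}
There is a randomized procedure that runs in time $n^{O(1)}e^{O(\ell^7)}$ on
every feasible pair. If the pair satisfies \eqref{eq:m} and is regular, then
with probability at least $n^{-O(1)}e^{-O(\ell^7)}$ it outputs a unit vector
$u'$ with $\ip{u'}x\ge e^{-O(\ell^3)}$.
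\end{proposition}

\section{Rounding: proof of Proposition \ref{prop:round}}\label{sec:round}

Let $M^{-1/2}$ be the pseudo-inverse of $M^{1/2}$. Define
\[
 P_{ab}=M^{-1/2}N_{ab}M^{-1/2},\quad P=\sum_{a,b}P_{ab}\ot e_ae_b^\top,\quad
 \psi=\frac{M^{1/2}z}{\sqrt m},\quad h=(\psi^\top P_{ab}\psi)_{a,b}.
\]
The algorithm knows $P$. It does not know the unit vector $\psi\in R$ or the
$n\times n$ matrix $h$. By \eqref{C2} and the symmetries of $N$,
\begin{equation}\label{eq:P}
 0\preceq P\preceq I,\qquad\sum_aP_{aa}\preceq LI,\qquad
 P_{ab}=P_{ba}=P_{ab}^\top.
\end{equation}
The range of $N$ lies in that of $M\ot I$, so $h_{ab}=z^\top N_{ab}z/m$.

Since $\tr X_1\le K$, regularity and \eqref{eq:m} give
\begin{equation}\label{eq:S}
 x^\top Sx\le(8K+1)\beta^2\le K^6m.
\end{equation}
Lemma~\ref{lem:local} implies $z^\top(Q_\tau+\tau I)^{-1}z\le1$. Evaluating
\eqref{C3} at $x^{\ot3}$ therefore gives $m(1-x^\top hx)\le2\tau K^6m\le m/2$.
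Together with \eqref{eq:P}, this shows
\begin{equation}\label{eq:h}
 0\preceq h\preceq I,\qquad\tr h\le L,\qquad x^\top hx\ge1/2.
\end{equation}
Put $\nu=\|h^p\|_F$, so that $2^{-p}\le\nu\le\sqrt L$. Steps 1--4 below find a
matrix correlated with $h^p$. Step~5 turns it into a vector correlated with $x$.

\subsection*{Step 1: a small subspace that nearly contains many copies of $\psi$}

Let $\xi_i=x\ot\psi^{\ot i}$ and $\xi=\xi_{p^2}$. We construct a subspace
$W\subseteq V\ot R^{\ot p^2}$ with
\begin{equation}\label{eq:W}
 \dim W\le n\big(\Lambda(\eta)/\eta\big)^{p^2}=ne^{O(\ell^7)},\qquad
 \dist(\xi,W)\le2p\epsilon\le\frac{\nu}{8\sqrt L}.
\end{equation}
Let $D=M_\lo^{1/2}$, and write $\psi=Dz/\sqrt m+\psi_\hi$. By regularity and
\eqref{eq:m},
\[
 \|\psi_\hi\|^2=\frac{z^\top M_\hi z}{m}\le\frac{x^\top X_2x}{m}
 \le\frac{8\beta^2\tr M_\hi}{m}\le\frac{8\beta^2\|M\|_F^2}{\mu m}\le\epsilon^2.
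\]
Define $\Theta=2K^4\beta^{-2}(I\ot D)Q'_\eta(I\ot D)\succeq0$ on $V\ot R$. We
have $1/m\le K^4\beta^{-2}$ and $2K^4\beta^{-2}\|D\|^2\le K^5/\epsilon^2$. Hence
Lemma~\ref{lem:local} gives
\begin{equation}\label{eq:Theta}
 [x\ot\psi]\preceq\Theta+\Big(\frac{K^5\eta}{\epsilon^2}+2\epsilon^2\Big)I
 =\Theta+3\epsilon^2I,\qquad
 \tr_R\Theta\preceq\frac{K^5\Lambda(\eta)}{\epsilon^2}I.
\end{equation}

Let $\Theta_i$ be the operator on $V\ot R^{\ot i}$ that acts as $\Theta$ on $V$
and the last copy of $R$, and as the identity on the other factors. Set $W_0=V$.
For $i\ge1$, compress $\Theta_i$ to $W_{i-1}\ot R$, and let $W_i$ be the span of
the eigenvectors with eigenvalue above $\epsilon^2$. By \eqref{eq:Theta}, the
compression has trace at most $K^5\epsilon^{-2}\Lambda(\eta)\dim W_{i-1}$.
Therefore
\[
 \dim W_i\le(\Lambda(\eta)/\eta)\dim W_{i-1}.
\]
This dimension bound holds for every feasible pair.

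By \eqref{eq:Theta} we also have $[\xi_i]\preceq\Theta_i+3\epsilon^2I$. So every
unit vector $v\in W_{i-1}\ot R$ orthogonal to $W_i$ satisfies
$\ip v{\xi_i}^2\le4\epsilon^2$. By Pythagoras,
\[
 \dist(\xi_i,W_i)^2\le\dist(\xi_{i-1},W_{i-1})^2+4\epsilon^2.
\]
Thus $W=W_{p^2}$ satisfies \eqref{eq:W}.

\subsection*{Step 2: estimators for $h^p$ with bounded variance}

On $R^{\ot p}\ot V$ let $H=\frac1p\sum_{i=1}^pP^{(i)}$, where $P^{(i)}$ acts as
$P$ on the $i$th copy of $R$ and on $V$. The operator $H$ and its blocks $H_{ab}$
again satisfy \eqref{eq:P}. On $V\ot R^{\ot p^2}$ define the symmetric operators
\[
 Z_{ab}=\sum_{c_1,\dots,c_{p-1}}
 I_V\ot H_{ac_1}\ot H_{c_1c_2}\ot\cdots\ot H_{c_{p-1}b},
 \qquad\Sigma=\sum_{a,b}Z_{ab}^2.
\]

\begin{lemma}\label{lem:var}
We have $\xi^\top Z_{ab}\xi=(h^p)_{ab}$, $\ \Sigma\preceq LI$, and
$\xi^\top\Sigma\xi\le56\nu^2$.
\end{lemma}
\begin{proof}
Let $\chi=\psi^{\ot p}$. Then $\chi^\top H_{ab}\chi=h_{ab}$, which gives the first
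claim.

Adjoin one more copy of $V$, and let $H_s$ act as $H$ on it and on the $s$th
group of $p$ copies of $R$. The $Z_{ab}$ are the blocks of $Z=H_1\cdots H_p$.
Since $0\preceq H_s\preceq I$, we have $Z^\top Z\preceq H_p^2\preceq H_p$.
Tracing out the adjoined copy gives $\Sigma\preceq LI$.

For the last claim, take an orthonormal basis $(f_\alpha)$ of $R^{\ot p}$ and
define $n\times n$ matrices by $(B_\alpha)_{ab}=f_\alpha^\top H_{ab}\chi$. They
are symmetric because $H_{ab}=H_{ba}$. Expanding each $Z_{ab}\xi$ in the product
basis gives
\[
 \xi^\top\Sigma\xi=\sum_{a,b}\|Z_{ab}\xi\|^2
 =\sum_{\alpha_1,\dots,\alpha_p}\|B_{\alpha_1}\cdots B_{\alpha_p}\|_F^2.
\]
Moreover $\sum_\alpha B_\alpha^2=(\chi^\top\ot I)H^2(\chi\ot I)$. In this
expression, a product $P^{(i)}P^{(j)}$ contributes $h^2$ if $i\ne j$. If $i=j$ it
contributes at most $h$, because $P^2\preceq P$. Hence
$\sum_\alpha B_\alpha^2\preceq h^2+h/p$. Lemma~\ref{lem:trace} and monotonicity
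of eigenvalues now give
\[
 \xi^\top\Sigma\xi\le\sum_s(s^2+s/p)^p,
\]
where $s$ runs over the eigenvalues of $h$. A term with $s\ge1/4$ is at most
$s^{2p}(1+4/p)^p\le e^4s^{2p}$. Since $p\ge4$, a term with $s<1/4$ is at most
$(s/2)^p\le4s\,8^{-p}$. The terms of the second kind sum to at most
$4L\,8^{-p}\le4^{-p}\le\nu^2$. Finally, $e^4+1<56$.
\end{proof}

\subsection*{Step 3: compression}

Let $\widehat Z_{ab}$ be the compression of $Z_{ab}$ to $W$. These matrices can
be computed in time $n^{O(1)}e^{O(\ell^7)}$, without forming the large tensor
space, as follows.

For each $i$, store the isometry $U_i$ that expresses an orthonormal basis of
$W_i$ in the product basis of $W_{i-1}\ot R$. If $\widehat X$ is the compression
of $X$ to $W_{i-1}$, then the compression of $X\ot X'$ to $W_i$ is
$U_i^\top(\widehat X\ot X')U_i$. The operator $\Theta_i$ is a sum of $n^2$
product operators, so this rule computes its compression, and hence $U_i$. The
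operators $Z_{ab}=Z^{(p)}_{ab}$ arise from the recursion
\[
 Z^{(0)}_{ab}=\delta_{ab}I_V,\qquad Z^{(s)}_{ab}=\sum_cZ^{(s-1)}_{ac}\ot H_{cb}.
\]
Each $H_{cb}$ is an average of $p$ product operators. So the same rule computes
the $n^2$ compressions of the $Z^{(s)}_{ab}$ to $W_{sp}$ from those at stage
$s-1$.

Let $\widehat\Sigma=\sum_{a,b}\widehat Z_{ab}^2$. It is at most the compression
of $\Sigma$ to $W$. The algorithm guesses a power of two
$\theta\in[512\nu,1024\nu]$. Since $2^{-p}\le\nu\le\sqrt L$, there are $O(p)$
candidates. Let $W'\subseteq W$ be the spectral subspace of $\widehat\Sigma$ for
the eigenvalues at most $\theta^2$, and let $\widetilde Z_{ab}$ be the
compression of $\widehat Z_{ab}/\theta$ to $W'$. For an $n\times n$ matrix $G$,
write $\widetilde Z(G)=\sum_{a,b}G_{ab}\widetilde Z_{ab}$. Put $\phi=h^p/\nu$, so
that $\|\phi\|_F=1$. We claim that
\begin{equation}\label{eq:pencil}
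 \sum_{a,b}\widetilde Z_{ab}^2\preceq I,\qquad
 \lambda_{\max}\big(\widetilde Z(\phi)\big)\ge\kappa:=2^{-11}.
\end{equation}
The first inequality is immediate from the definition of $W'$.

For the second, let $\mathcal Z(v,w)=(v^\top Z_{ab}w)_{a,b}$. This is bilinear
and symmetric in $v,w$, and
\[
 \|\mathcal Z(v,w)\|_F\le\|v\|\,\|\Sigma^{1/2}w\|.
\]
For $v,w\in W$, the same bound holds with $\widehat\Sigma$ in place of $\Sigma$.
Let $\xi'$ and $\xi''$ be the projections of $\xi$ onto $W$ and $W'$. By
\eqref{eq:W} and Lemma~\ref{lem:var},
\begin{gather*}
 \|\mathcal Z(\xi',\xi')-h^p\|_F\le2\sqrt L\,\|\xi-\xi'\|\le\nu/4,\\
 \|\widehat\Sigma^{1/2}\xi''\|\le\|\widehat\Sigma^{1/2}\xi'\|
 \le\|\Sigma^{1/2}\xi'\|\le\sqrt{56}\,\nu+\nu/8\le8\nu.
\end{gather*}
The second line gives $\|\xi'-\xi''\|\le8\nu/\theta\le1/64$. Therefore
\[
 \|\mathcal Z(\xi',\xi')-\mathcal Z(\xi'',\xi'')\|_F
 =\|\mathcal Z(\xi'-\xi'',\,\xi'+\xi'')\|_F\le16\nu/64=\nu/4.
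\]
It follows that
\[
 \ip{\xi''}{\widetilde Z(\phi)\xi''}
 =\frac{\ip\phi{\mathcal Z(\xi'',\xi'')}}{\theta}\ge\frac{\nu}{2\theta}\ge\kappa.
\]
Since $\|\xi''\|\le1$, this proves \eqref{eq:pencil}.

\subsection*{Step 4: Gaussian rounding}

Draw an $n\times n$ matrix $G$ with independent standard Gaussian entries. Let
$v$ be a unit eigenvector for the largest eigenvalue of $\widetilde Z(G)$, and
put
\[
 U=(v^\top\widetilde Z_{ab}v)_{a,b},\qquad\sigma=UU^\top.
\]
By \eqref{eq:pencil}, $\tr\sigma=\|U\|_F^2\le1$.

Write $G=\zeta\phi+G_\perp$, where $\zeta=\ip G\phi$ is a standard Gaussian
independent of $G_\perp$. Let $r=\dim W'$ and $\omega=\sqrt{2\log(2r)}$. By
Jensen's inequality and \eqref{eq:tropp},
$\E\|\widetilde Z(G_\perp)\|\le\E\|\widetilde Z(G)\|\le\omega$. By Markov's
inequality and independence, the event
\[
 \|\widetilde Z(G_\perp)\|\le2\omega\quad\text{and}\quad\zeta\ge8\omega/\kappa
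\]
has probability at least $\frac12\Pr(\zeta\ge8\omega/\kappa)$. This is at least
$(2r)^{-O(1)}$, because $\kappa$ is an absolute constant. On this event,
\[
 \zeta\ip U\phi=\zeta\,v^\top\widetilde Z(\phi)v
 \ge\lambda_{\max}\big(\widetilde Z(G)\big)-2\omega
 \ge\zeta\kappa-4\omega\ge\zeta\kappa/2.
\]
So $\ip U{h^p}\ge2^{-12}\nu$. By Cauchy--Schwarz,
\[
 \ip U{h^p}^2=\ip{h^{1/2}U}{h^{p-1/2}}^2\le\ip h\sigma\,\tr h^{2p-1}.
\]
Splitting the eigenvalues at $1/4$ gives
$\tr h^{2p-1}\le4\nu^2+L\,4^{2-2p}\le5\nu^2$. Hence
\begin{equation}\label{eq:sigma}
 \ip h\sigma\ge2^{-24}/5\ge K^{-5}.
\end{equation}

\subsection*{Step 5: from $\sigma$ to a vector}

The procedure outputs a sample from
\[
 X_3=\tr_2\big((I\ot\sigma^{1/2})\,Y\,(I\ot\sigma^{1/2})\big)\succeq0.
\]
By \eqref{eq:Y}, $\tr X_3=\ip{\tr_1Y}\sigma\le L\Lambda(\eta)$. Take the inner
product of \eqref{C4} with $[x]\ot[x]\ot\sigma$ and use \eqref{eq:S}. This gives
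\[
 m\ip h\sigma\le K^6m\,(x^\top X_3x+\eta L).
\]
By \eqref{eq:par} we have $\epsilon\le L^{-3/2}$ and $L\ge K^7$, so
$\eta L\le K^{-35}$. With \eqref{eq:sigma}, we obtain
$x^\top X_3x\ge K^{-11}-K^{-35}\ge K^{-12}$. By Lemma~\ref{lem:sample}, with
probability at least $1/24$ the output $u'$ satisfies
\[
 \ip{u'}x\ge\big(2K^{12}L\Lambda(\eta)\big)^{-1/2}=e^{-O(\ell^3)}.
\]
The guess of $\theta$, the event in Step~4 and this last event occur together
with probability at least
$\Omega(1/p)\,(2r)^{-O(1)}\ge n^{-O(1)}e^{-O(\ell^7)}$. This proves
Proposition~\ref{prop:round}.\qed

\section{Proof of Theorem \ref{thm:core}}

One trial of the algorithm is as follows. Choose $u_0$ uniformly from
$\{\pm e_1,\dots,\pm e_n\}$. Then, for $j=0,1,\dots$ as long as
$\beta_j:=2^j/\sqrt n\le1$:
\begin{enumerate}
\item Run the algorithm of Lemma~\ref{lem:sdp} with $(u,\beta)=(u_j,\beta_j)$.
\item Run the procedure of Proposition~\ref{prop:round} on the resulting pair,
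and add its output to the list.
\item Choose $i\in\{1,2\}$ uniformly, and let $u_{j+1}$ be a sample from $X_i$.
\end{enumerate}
The trial stops if step~1 finds no feasible pair within its time bound, or if
$X_i=0$ in step~3. Step~2 outputs nothing if it meets a zero subspace or if
$X_3=0$. A trial takes time $n^{O(1)}e^{O(\ell^7)}$.

With probability at least $1/(2n)$ we have $\ip{u_0}x\ge\beta_0$. Suppose that
$\ip{u_j}x\ge\beta_j$. If the pair found in round $j$ is regular, then step~2
succeeds with the probability given by Proposition~\ref{prop:round}. Otherwise
$x^\top X_ix>8\beta_j^2\tr X_i$ for some $i$. This forces $8\beta_j^2<1$, so
round $j+1$ exists. By Lemma~\ref{lem:sample}, we then have
$\ip{u_{j+1}}x\ge2\beta_j=\beta_{j+1}$ with probability at least $1/48$.

The number of doublings is at most $\log_2n$. Hence one trial produces a unit
vector $u$ with $\ip ux\ge e^{-O(\ell^3)}$ with probability at least
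\[
 \frac1{2n}\cdot48^{-\log_2n}\cdot n^{-O(1)}e^{-O(\ell^7)}
 =n^{-O(1)}e^{-O(\ell^7)}.
\]
Running $n^{O(1)}e^{O(\ell^7)}$ independent trials raises this probability to at
least $1/2$.\qed

\end{document}
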